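\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{exam}[theo]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Ao}{\mathbb{A}^1}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\GV}{\mathrm{GV}}
\newcommand{\Fl}{\mathrm{Fl}}

\title[A modular formula for DT invariants]{A modular formula for Donaldson-Thomas invariants without elliptic fibration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For fourteen families of Calabi-Yau three-folds of Picard number one, we express the curve counting invariants in every genus and degree as finite sums of Fourier coefficients of a single collection of $E_8\times E_8$ quasi-Jacobi forms.
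\end{abstract}

\maketitle

\section{Introduction}

The Donaldson-Thomas invariants of a Calabi-Yau three-fold $X$ are virtual counts of its stable sheaves. Their dependence on the stability condition is described by the wall crossing formulas of Joyce-Song \cite{JS}, Kontsevich-Soibelman \cite{KS} and Kiem-Li \cite{KL}. Assuming a Bogomolov-Gieseker inequality, Feyzbakhsh-Thomas \cite{FT} used wall crossing to reduce all ranks to rank one. In rank one the invariants count curves; they are equivalent to the Gromov-Witten invariants by the MNOP conjecture \cite{MNOP}, proved by Pardon \cite{Pa}. These theorems compare invariants with each other, and they leave open what the curve counts are.

When $X$ has an elliptic fibration, the answer is expected to be given by Jacobi forms \cite{HKK}. Following the predictions of Hosono-Saito-Stienstra \cite{HSS}, Oberdieck-Pixton \cite{OP} proved a statement of this kind in all genera for the Schoen three-fold, which has Picard number $19$.

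A three-fold of Picard number one has no fibration. For such $X$ one has degeneration algorithms \cite{MP} and the holomorphic anomaly equation \cite{BCOV,CGL}. The latter leaves an ambiguity in each genus. The known boundary conditions, including those obtained by wall crossing, remove it only up to a finite genus \cite{HKQ,AFKPS,AKP}.

In this paper we show that the Jacobi forms of the Schoen three-fold also count the curves on many three-folds \emph{of Picard number one, in every genus and degree}. Among them are all Calabi-Yau complete intersection three-folds in projective space other than the quintic.

The three-folds in question are denoted by $X(d,d')$, where $1\le d\le d'\le 5$ and $(d,d')\neq(1,5)$. They are cut out by equations of the type defining a del Pezzo variety of degree $d$, together with equations of the type defining one of degree $d'$ (Definition \ref{def-X}). Their usual names are as follows, where $G=Gr(2,5)\subset\PP^9$ and $G'$ is a general translate of $G$.
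\[
\begin{array}{c|ccccc}
d\,\backslash\, d'&1&2&3&4&5\\ \hline
1&X_{6,6}&X_{6,4}&X_6&X_{6,2}&\\
2&&X_{4,4}&X_{4,3}&X_{4,2}&\text{double cover of }G\cap(1,1,1)\\
3&&&X_{3,3}&X_{3,2,2}&G\cap(1,1,3)\\
4&&&&X_{2,2,2,2}&G\cap(1,2,2)\\
5&&&&&G\cap G'
\end{array}
\]
The first four columns contain ten of the thirteen hypergeometric families.

We write $N_{g,\beta}$ for connected Gromov-Witten invariants, and define the Gopakumar-Vafa invariants by
\begin{equation}\label{GV}
\sum_{g,\,\beta\ne0}N_{g,\beta}\lambda^{2g-2}Q^\beta=\sum_{g,\,\beta\ne0}\GV_{g,\beta}\sum_{r\ge1}\frac1r\Bigl(2\sin\frac{r\lambda}2\Bigr)^{2g-2}Q^{r\beta}.
\end{equation}
On $X(d,d')$ we index curve classes by their degree $\delta$ with respect to $\cO(1)$.

Let $R$ and $R'$ be the blow-ups of $\PP^2$ at the base points of two general pencils of cubics. The Schoen three-fold \cite{Sch} is $\Sigma=R\times_{\PP^1}R'$. Let $h$ be the class of a line, $e_1,\dots,e_9$ the exceptional curves and $F=3h-\sum e_i$ the fiber class of $R$; we use primes for $R'$. A curve class of $\Sigma$ is a pair
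\[
\beta=(\alpha,\alpha')=\Bigl(ah-\sum m_ie_i,\ a'h'-\sum m'_je'_j\Bigr),\qquad n:=\alpha\cdot F=\alpha'\cdot F'.
\]
Let $z$ and $z'$ be variables in the complexifications of the $E_8$ lattices $\langle e_9,F\rangle^\perp$ and $\langle e'_9,F'\rangle^\perp$. For fixed $n$ we form
\[
\Phi_{g,n}=\sum_\beta N_{g,\beta}(\Sigma)\,q_1^{m_9+n/2}q_2^{m'_9+n/2}e^{2\pi i(z\cdot\alpha+z'\cdot\alpha')}.
\]
By \cite[Thm.~1]{OP}, for $(g,n)\ne(0,0),(1,0)$,
\begin{equation}\label{OP}
\Delta(q_1)^{n/2}\Delta(q_2)^{n/2}\,\Phi_{g,n}\ \in\ \widetilde J_{2g-2+6n,\,n}\otimes\widetilde J_{2g-2+6n,\,n}.
\end{equation}
Here $\widetilde J_{\ell,n}$ is the finite dimensional space of polynomials in the Eisenstein series $E_2$ and weak $E_8$ Jacobi forms, of weight $\ell$ and index $n$. Apart from degree zero terms, the two remaining series are $\Phi_{0,0}=0$ and $\Phi_{1,0}=-\frac12\log\Delta(q_1)\Delta(q_2)$.

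For $\delta\geq1$, we let $\Lambda_\delta$ be the set of classes $\beta$ such that
\begin{gather}
n+m_1+\dots+m_d+m'_1+\dots+m'_{d'}=\delta,\label{deg}\\
0\le a,a'\le6\delta,\qquad (a,a')\ne(0,0),\label{cut}\\
m_i\le a,\qquad m'_j\le a',\qquad 0\le n\le3(a+a').\label{auto}
\end{gather}
Since $\sum m_i=3a-n$ and $\sum m_j'=3a'-n$, this set is finite.

\begin{theo}\label{main}
Let $X=X(d,d')$ and $\nu=dd'+(9-d)(9-d')$. For all $g\ge0$ and $\delta\ge1$,
\[
\GV_{g,\delta}(X)=\sum_{\beta\in\Lambda_\delta}\GV_{g,\beta}(\Sigma)+\begin{cases}\nu&\text{if }(g,\delta)=(0,1),\\0&\text{otherwise.}\end{cases}
\]
Equivalently, in terms of the Fourier coefficients of the $\Phi_{g,n}$,
\begin{equation}\label{mainGW}
\sum_gN_{g,\delta}(X)\lambda^{2g-2}=\frac{\nu}{\delta\,(2\sin(\delta\lambda/2))^2}+\sum_g\sum_{\beta\in\Lambda_\delta}N_{g,\beta}(\Sigma)\lambda^{2g-2}.
\end{equation}
\end{theo}

The series $\Phi_{g,n}$ are the same for all fourteen families. The three-fold enters only through $\nu$ and the linear equation \eqref{deg}.

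The proof has a global and a local part. We degenerate $X$ to a three-fold whose singularities are $d+d'$ cones over del Pezzo surfaces, and we find that its resolution $Y$ is a flop of $\Sigma$. We then compare the resolution of a del Pezzo cone with its smoothing, by joining their compactifications through flops and two conifold transitions. This shows that the invariants of $X$ are sums of those of $Y$. Infinitely many classes of $Y$ have degree $\delta$, and the comparison also shows that their contributions cancel outside the range $a,a'\le 6\delta$.

Our treatment of flops and conifold transitions is that of Li-Ruan \cite{LR}. The effect of del Pezzo transitions on quantum cohomology was studied by Mi \cite{Mi} and Lee-Wang-Wang \cite{LWW}. Building Calabi-Yau three-folds from pairs of del Pezzo varieties is an idea of Galkin and Inoue (see \cite{In}, where fiber products of elliptic surfaces appear on the mirror side). Conifold transitions from genus one fibrations to hypergeometric three-folds are used in the physics literature \cite{PS}. The new points here are the passage from $\Sigma$ to $X(d,d')$ and the finite formula that results.

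Some limits of the theorem should be stated. Of the three remaining hypergeometric families, $X_8$ satisfies a less explicit formula (Theorem \ref{octic}), while the quintic and $X_{10}$ are not reached. Also, \eqref{OP} determines each $\Phi_{g,n}$ only up to finitely many coefficients; these come from the Gromov-Witten theories of $R$ and of an elliptic curve, as in \cite{OP}. Finally, the modularity here differs from the S-duality conjecture for two dimensional sheaves (cf.~\cite{AFKPS}), which we do not prove.

We return to sheaves. Let $\mathrm{DT}'(X)$ be the generating series of the Donaldson-Thomas invariants of ideal sheaves of subschemes of dimension at most one, with $q$ recording the Euler characteristic and $Q$ the degree, divided by its degree zero part. Its coefficients are rational functions of $q$ \cite{Br}.

\begin{coro}\label{cor}
For $X=X(d,d')$, after the substitution $-q=e^{i\lambda}$,
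\[
\mathrm{DT}'(X)=\prod_{m\ge1}\bigl(1-(-q)^mQ\bigr)^{m\nu}\cdot\exp\Bigl(\sum_{\delta\ge1}\sum_{\beta\in\Lambda_\delta}\sum_{g\ge0}N_{g,\beta}(\Sigma)\lambda^{2g-2}Q^\delta\Bigr).
\]
\end{coro}

Whenever $X$ satisfies the inequality required in \cite{FT}, this supplies the input of their wall crossing formula in every rank.

Section 2 collects what we need about degenerations, flops and nodes. Section 3 contains the local comparison, and Section 4 constructs the degeneration of $X(d,d')$. Theorem \ref{main} and Corollary \ref{cor} are proved in Section 5. The Appendix treats $X_8$. We work over $\CC$, and curve classes are taken up to numerical equivalence.

\section{Curve counting and conifold transitions}

This section recalls the degeneration formula and applies it to nodes.

\subsection{The degeneration formula}\label{sec-deg}

Let $\cX$ be a smooth four-fold, projective over a smooth pointed curve. Suppose that the central fiber is a reduced union $Y_1\cup Y_2$ of smooth divisors meeting transversally along $D$, and that the other fibers are smooth. We allow $Y_2$ and $D$ to be disconnected. We also allow a divisor in $\cX$, smooth over the curve and disjoint from $Y_2$, relative to which all invariants are taken. Fix some line bundles on $\cX$, one of them relatively ample.

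The degeneration formula \cite{Li,LR,AF} computes the sum of the connected genus $g$ invariants of a smooth fiber over all classes of given degrees. The answer is a finite sum over connected bipartite graphs $\Gamma$ with numbered edges. Each edge $e$ has a contact order $\mu_e\ge1$. Each vertex $v$ has a genus $g_v$ and a curve class in $Y_1$ or $Y_2$. The degrees add up to the given ones, and $\sum g_v+b_1(\Gamma)=g$.

A vertex of valence $\ell$ defines a moduli space of connected relative stable maps. We call the push-forward of its virtual class to $D^\ell$ its \emph{evaluation class}. If $\Gamma$ has $s$ edges, its contribution is $\prod\mu_e/s!$ times the intersection of the evaluation classes along the diagonals.

For a three-fold $W$ relative to $D$, a class $\beta$ with $D\cdot\beta=k$ and $\ell$ contact points has virtual dimension
\begin{equation}\label{vd}
-K_W\cdot\beta-k+\ell,
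\end{equation}
independently of the genus.

\subsection{Caps}

\begin{defi}
A \emph{cap} is a smooth projective three-fold $W$ with a smooth connected divisor $S$ such that $K_W=-2S$.
\end{defi}

Let $k=S\cdot\beta>0$. On a cap, \eqref{vd} equals $k+\ell\ge2\ell=\dim S^\ell$. So the evaluation class vanishes unless $\ell=k$, that is, unless all contact orders are one. In that case it equals
\[
P_{g,\beta}(W)\cdot[S^k]
\]
for a rational number $P_{g,\beta}(W)$, which is a deformation invariant of the cap.

\subsection{Flops and smoothings}

Let $W$ be either a projective Calabi-Yau three-fold or a cap. We write $I_{g,\beta}(W)$ for $N_{g,\beta}(W)$ in the first case. In the second case we write it for $P_{g,\beta}(W)$, and consider only classes with $S\cdot\beta>0$.

Let $C_1,\dots,C_r\subset W$ be disjoint $(-1,-1)$-curves, disjoint from $S$. Let $\tilde W$ be the blow-up along them, with exceptional divisors $E_i\cong\PP^1\times\PP^1$. A class $\beta$ of $W$ has a unique lift $\tilde\beta$ with $E_i\cdot\tilde\beta=0$ for all $i$. We let $\tilde I_{g,\beta}$ be the invariant of $\tilde W$ in the class $\tilde\beta$, defined like $I_{g,\beta}$, but relative also to $E=\bigcup E_i$.

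The next lemma is essentially in \cite{LR}. We include the argument because we need it for caps.

\begin{lemm}\label{node}
\begin{enumerate}
\item If $\beta\notin\ZZ[C_i]$ for all $i$, then $I_{g,\beta}(W)=\tilde I_{g,\beta}$.
\item Suppose the nodal three-fold $\bar W$ obtained by contracting the $C_i$ is the central fiber of a projective family $\cW$ over a curve, with smooth total space and smooth general fiber $W_t$, and that $S$ extends to the family. Fix line bundles on $\cW$, one of them relatively ample. Then
\[
\sum I_{g,\beta_t}(W_t)=\sum\tilde I_{g,\beta},
\]
where both sums are over the classes of given degrees, not all zero.
\end{enumerate}
\end{lemm}

\begin{proof}
For (1), we blow up $\bigcup C_i\times0$ in $W\times\Ao$. The central fiber is the union of $\tilde W$ and $r$ copies of $B=\PP(\cO_{\PP^1}(-1)^{2}\oplus\cO)$. For (2), we make a base change of order two and blow up the nodes of the total space. The central fiber is the union of $\tilde W$ and $r$ copies of a smooth quadric three-fold $B$.

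In both cases $B$ meets $\tilde W$ along some $E_i$, and $-K_B=3E_i$. By \eqref{vd}, a vertex in $B$ of valence $\ell>0$ has virtual dimension $2k+\ell>2\ell$. Its evaluation class therefore vanishes, and only graphs with one vertex contribute.

A single vertex in $B$ has degree zero on $E_i$. In (1) its class is then a multiple of $[C_i]$, and in (2) it is zero. Both are excluded. A single vertex in $\tilde W$ contributes $\tilde I_{g,\beta}$.
\end{proof}

Let $W^+$ be a projective three-fold obtained from $\tilde W$ by contracting each $E_i$ along one of its two rulings. We identify the divisor classes of $W$ and $W^+$ by strict transform, and their curve classes by duality. The two pull-backs of a divisor to $\tilde W$ differ by a combination of the $E_i$, so the lift $\tilde\beta$ is the same for $W$ and $W^+$.

\begin{coro}\label{flop}
Consider classes $\beta$ lying in no $\ZZ[C_i]$.
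\begin{enumerate}
\item $I_{g,\beta}(W)=I_{g,\beta}(W^+)$.
\item If $I_{g,\beta}(W)\ne0$ and $L$ is nef on $W^+$, then $L\cdot\beta\ge0$.
\item If $\bar W$ has an ample divisor $A$, then only finitely many $\beta$ of a given $A$-degree have $I_{g,\beta}(W)\neq0$.
\end{enumerate}
\end{coro}

\begin{proof}
Lemma \ref{node}(1) gives (1), and (2) follows. If $\tilde I_{g,\beta}\ne0$, then $\tilde\beta$ is effective. Its degree for the ample class $A-\epsilon E$ is $A\cdot\beta$. This gives (3).
\end{proof}

\section{Del Pezzo caps}

Let $S$ be a del Pezzo surface of degree $d\le5$, presented as the blow-up of $\PP^2$ at $9-d$ points, and let $h$ be the class of a line. Here we compare two caps with boundary $S$.

The first is the projective completion $\PP_S$ of the total space of $K_S$, with $S$ the section at infinity. We denote its zero section by $S_0$, and pull $h$ back to it. The second is a smooth del Pezzo three-fold $V$ of degree $d$, with $S\in|-\frac12K_V|$. For each $d\le5$ such pairs $(V,S)$ form one deformation family \cite{Fu}. For $k>0$ we put
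\[
P_g(W;k,a)=\sum_{S\cdot\beta=k,\ h\cdot\beta=a}P_{g,\beta}(W),\qquad P_g(V;k)=\sum_{S\cdot\beta=k}P_{g,\beta}(V),
\]
where $W$ is any cap with a given divisor class $h$.

\begin{prop}\label{local}
Let $k>0$.
\begin{enumerate}
\item The sum $P_g(\PP_S;k,a)$ has finitely many non-zero terms.
\item It vanishes unless $0\le a\le6k$.
\item $\sum_aP_g(\PP_S;k,a)=P_g(V;k)$.
\end{enumerate}
\end{prop}

We compare both caps with a third one, which occurs in the classification of singular del Pezzo three-folds \cite{Pr}.

\subsection{Blow-ups of the flag variety}

Let $\Fl\subset\PP^2\times\PP^2$ be the flag variety. It is a del Pezzo three-fold of degree $6$ in $\PP^7$. Let $W_d$ be its blow-up at $6-d$ distinct points, let $\xi=-\frac12K_{W_d}$, and let $h$ be the pull-back of a line from the first $\PP^2$.

We use the following theorem of Shin \cite{Sh}. Let $\bar V$ be a three-fold with at most nodes such that $-K_{\bar V}=2\xi$, with $\xi$ ample and Cartier. If $\xi^3\ge3$, then $\xi$ is very ample. If $\xi^3=2$, then $\bar V$ is a double cover of $\PP^3$ branched along a quartic. If $\xi^3=1$, then $\bar V$ is a double cover of $\PP(1,1,1,2)$. In the last two cases $\xi$ is the pull-back of $\cO(1)$.

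\begin{lemm}\label{nodal}
For a Zariski dense set of choices of the points, $\xi$ is nef with $\xi^3=d$, and the curves of $\xi$-degree zero are finitely many disjoint $(-1,-1)$-curves.
\end{lemm}

\begin{proof}
The assertion holds for $W_6=\Fl$. Suppose it holds for $W=W_c$ with $c\ge2$. The anticanonical model $\bar V$ of $W$ has only nodes, and $\xi$ descends to an ample line bundle on it. By Shin's theorem, $|\xi|$ defines a morphism $\phi:W\to\PP^{c+1}$ which is an immersion at a general point. We blow up a very general point $p$. With $E$ the exceptional divisor, the new class is $\xi-E$. It has cube $c-1$ and is ample on $E$.

Let $C\subset W$ be an irreducible curve through $p$. If $\phi(C)$ is not a line, some hyperplane contains $\phi(p)$ and a second point of $\phi(C)$ without containing $\phi(C)$. Hence $\xi\cdot C>\mathrm{mult}_pC$. If $\phi(C)$ is a line, then $C$ is smooth at $p$. So $\xi-E$ is nef. Its curves of degree zero are the old ones and the strict transforms of the curves $L\ni p$ with $\xi\cdot L=1$. Each such $L$ maps isomorphically onto a line.

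We claim that $L$ does not pass through a node of $\bar V$. Otherwise some node $o$ is joined to a general point by a curve of degree one. If $c\ge3$, then $\bar V$ is a cone with vertex $o$ and has multiplicity $c>2$ there, which is absurd. If $c=2$, we write the branch quartic as $q_2x_0^2+q_3x_0+q_4$, where $o$ lies over $(1:0:0:0)$ and $q_2$ is a non-degenerate form in $x_1,x_2,x_3$. The quartic is a square on the general line through this point, so $q_3^2=4q_2q_4$. Then it equals $q_2(x_0+l)^2$ for a linear form $l$, contradicting the normality of $\bar V$. The claim follows.

Since $p$ is very general, $L$ is free. Since $-K_W\cdot L=2$, its normal bundle is trivial. So its strict transform is a $(-1,-1)$-curve. The curves of degree one in $\bar V$ form a bounded family, so there are finitely many $L$. As $\phi$ is an immersion at $p$, distinct $L$ map to distinct lines. They therefore meet only at $p$, with distinct tangent directions, and their strict transforms are disjoint.
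\end{proof}

If the points lie on a smooth hyperplane section $S_6\subset\Fl$, its strict transform makes $W_d$ a cap. The choices of $S_6$ and of $6-d$ distinct points on it form an irreducible variety, so these caps are deformation equivalent. This variety dominates $\Fl^{6-d}$, because it is open in a projective bundle over the locus of linearly independent points.

We may therefore compute $P_{g,\beta}(W_d)$ for a choice where Lemma \ref{nodal} holds and the boundary is a del Pezzo surface. The boundary then contains no curve of $\xi$-degree zero, hence meets none.

\begin{lemm}\label{WV}
For given $g$ and $k>0$, only finitely many $\beta$ with $\xi\cdot\beta=k$ have $P_{g,\beta}(W_d)\ne0$. They satisfy $0\le h\cdot\beta\le6k$, and
\[
\sum_aP_g(W_d;k,a)=P_g(V;k).
\]
\end{lemm}

\begin{proof}
Let $\bar V$ be the anticanonical model of $W_d$. The finiteness is Corollary \ref{flop}(3).

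A nodal Fano three-fold has unobstructed deformations and $H^2(T)=0$, so every deformation of its nodes is induced by a global one (\cite{Fr}, \cite[\S1]{Na}). Hence $\bar V$ has a projective smoothing with smooth total space. The line bundle $\xi$ and the boundary extend, since $H^2(\cO_{\bar V})=H^1(\xi)=0$. The general fiber is a smooth del Pezzo three-fold of degree $d$. Lemma \ref{node} now gives the displayed identity.

Since $h$ is nef, $h\cdot\beta\ge0$. For the upper bound we first show that $6\xi-h$ is movable. Let $d=1$, and let $\iota$ be the covering involution of $\bar V\to\PP(1,1,1,2)$. It acts on $\mathrm{Cl}(\bar V)=\mathrm{Pic}(W_1)$. The class $h+\iota h$ comes from the quotient, so it is a multiple of $\xi$. From $\xi^2\cdot h=3$ and $\xi^3=1$ we get $\iota h=6\xi-h$, which is movable because $h$ is. For $d>1$ we push this linear system forward along a further blow-up $W_1\to W_d$.

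As $-K_{W_d}$ is nef and big, the minimal model program for $6\xi-h$ exists and terminates \cite{BCHM}. Each step is small because the divisor is movable. A smooth three-fold has no small $K$-negative extremal contraction \cite{Mo}. So the first step is a flop. It preserves smoothness \cite{Ko} and the anticanonical model, and the same reasoning applies to the later steps. Thus $6\xi-h$ is nef on a projective small resolution of $\bar V$. Corollary \ref{flop}(2) gives $h\cdot\beta\le6k$.
\end{proof}

\subsection{From $\PP_S$ to $W_d$}

\begin{proof}[Proof of Proposition \ref{local}]
The divisor $S+h$ on $\PP_S$ is semiample. Its curves of degree zero are the $9-d$ exceptional curves of $S_0\to\PP^2$, which are disjoint $(-1,-1)$-curves. So (1) follows from Corollary \ref{flop}(3). By Lemma \ref{WV}, it remains to prove
\begin{equation}\label{PW}
P_g(\PP_S;k,a)=P_g(W_d;k,a).
\end{equation}

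Let $S_6$ be the blow-up of $\PP^2$ at the first three points. Then $S$ is the blow-up of $S_6$ at points $p_1,\dots,p_{6-d}$. Let $W'$ be the blow-up of $\PP_{S_6}$ at the $p_i$, placed on the section at infinity. It is a cap with boundary $S$. The strict transforms of the fibers through the $p_i$ are $(-1,-1)$-curves.

Flopping these curves gives $\PP_S$. Indeed, blowing them up in $W'$ is the same as blowing up $\PP_{S_6}\times_{S_6}S$ along the exceptional curves over the $p_i$ in its section at infinity, and the resulting elementary transformation of this $\PP^1$-bundle is $\PP_S$. By Corollary \ref{flop}(1), $\PP_S$ and $W'$ have the same invariants, class by class.

Next we take the $\PP^3$-bundle over $\PP^2$ with base coordinates $x_1,x_2,x_3$ of bidegree $(1,0)$, and fiber coordinates $y_1,y_2,y_3$ of bidegree $(0,1)$ and $w$ of bidegree $(1,1)$. In its product with $\Ao$ we define $\cW$ by
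\[
x_1y_1-tw=x_2y_2+tw=x_3y_3.
\]
The divisor $w=0$ is $S_6\times\Ao$. For $t\ne0$ we eliminate $w$, and the fiber is the flag variety $x_1y_1+x_2y_2=2x_3y_3$.

The central fiber is the image of $\PP_{S_6}$ under $(x,y,[\rho:w])\mapsto(x,\rho y,w)$. It is singular only at the three points where $y=0$ and $x$ is a coordinate point. Near $x=(0:0:1)$, setting $x_3=w=1$ and eliminating $y_3$, the family is $x_1y_1-x_2y_2=2t$. The other two points are similar. Thus $\cW$ is smooth, and its central fiber has three nodes, with small resolution $\PP_{S_6}$.

We now blow up the sections $p_i\times\Ao\subset S_6\times\Ao$. The general fiber becomes $W_d$, and the small resolution of the central fiber becomes $W'$. We apply Lemma \ref{node} with the boundary, $h$ and a relatively ample line bundle. Then we sum over the ample degree. For fixed $(k,a)$ only finitely many classes contribute on either side, by (1) and Lemma \ref{WV}. This proves \eqref{PW}.
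\end{proof}

\section{The three-folds $X(d,d')$}

Our aim here is to degenerate $X(d,d')$ to the union of a flop of the Schoen three-fold and some del Pezzo caps.

\subsection{The degeneration}

By a \emph{system of type $d$} we mean one equation of degree $6$, $4$ or $3$ for $d=1$, $2$ or $3$; two equations of degree $2$ for $d=4$; and the five $4\times4$ Pfaffians of a skew $5\times5$ matrix of linear forms for $d=5$. Let $\mathbf w_1=(2,3)$, $\mathbf w_2=(2)$, and let $\mathbf w_d$ be empty for $d\ge3$. In its anticanonical embedding, a del Pezzo surface of degree $d$ is defined by a system of type $d$ in $\PP(1^{d+1},\mathbf w_d)$.

\begin{defi}\label{def-X}
We denote by $X(d,d')$ any subscheme of $\PP(1^{d+d'},\mathbf w_d,\mathbf w_{d'})$ defined by a system of type $d$ and a system of type $d'$, whose punctured affine cone is smooth of dimension four with free $\CC^*$-action.
\end{defi}

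These form a smooth family over an open subset of a vector space, so they are deformation equivalent. For $(d,d')=(1,3),(1,4),(2,4)$, a general equation of degree $3$ or $2$ eliminates one variable. This accounts for the names $X_6$, $X_{6,2}$ and $X_{4,2}$ in the table.

Let $S$ and $S'$ be general del Pezzo surfaces of degrees $d$ and $d'$, with anticanonical affine cones $\hat S$ and $\hat S'$. On each we choose two general anticanonical sections. They define maps
\[
u=(u_1,u_2):\hat S\longrightarrow\CC^2,\qquad u:\hat S'\longrightarrow\CC^2.
\]
The two pencils have transversal base points $p_1,\dots,p_d$ and $p'_1,\dots,p'_{d'}$, and their singular members lie over disjoint subsets of $\PP^1$. We complete $u$ to coordinates $(u,x)$ on $\hat S$ and $(u,x')$ on $\hat S'$.

We choose a smooth del Pezzo three-fold $V$ with equations $f(u,x,s^r)=0$, in which $s$ has weight one and $S$ is the divisor $s=0$. For $d\le4$, we let $r$ be the degree of the equations of $S$ and add general multiples of $s^r$ to them. For $d=5$, we take $r=1$ and realize $S$ as a hyperplane section of the del Pezzo three-fold of degree $5$. We choose $V'$, $f'$ and $r'$ in the same way.

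Let $\psi'(x')$ be a polynomial of degree $r$ vanishing at no $p'_j$. It exists because $|-rK_{S'}|$ has no base point unless $r=d'=1$. We choose $\psi(x)$ of degree $r'$ similarly. This is where the pair $(1,5)$ is excluded. We define $\cX\subset\PP(1^{d+d'},\mathbf w_d,\mathbf w_{d'})\times\Ao$ by
\begin{equation}\label{family}
f\bigl(u,x,t^r\psi'(x')\bigr)=0,\qquad f'\bigl(u,x',t^{r'}\psi(x)\bigr)=0.
\end{equation}
Its central fiber is $X_0=(\hat S\times_{\CC^2}\hat S'-0)/\CC^*$. Replacing the cones by the total spaces of $K_S$ and $K_{S'}$, we obtain a birational morphism $Y\to X_0$, where
\begin{equation}\label{Y}
Y=\bigl\{[v:v']\in\PP(K_S\oplus K_{S'})\ \big|\ u(v)=u(v')\bigr\}.
\end{equation}
Here the projective bundle is the bundle of lines over $S\times S'$. The locus $v=0$ is the union of the surfaces $S_j=S\times p'_j$, and the locus $v'=0$ is the union of the surfaces $S'_i=p_i\times S'$. These $d+d'$ surfaces are disjoint. We let $D$ be their union.

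\begin{lemm}\label{degen}
Over a neighborhood of $t=0$, there is a smooth blow-up of $\cX$ whose general fiber is $X(d,d')$. Its central fiber is the reduced transversal union of $Y$, a copy of $V$ glued along each $S_j$, and a copy of $V'$ glued along each $S'_i$.
\end{lemm}

\begin{proof}
The group $\CC^*$ acts freely on $\hat S-0$ and $\hat S'-0$, hence on the punctured cone over $X_0$. The map $u:\hat S-0\to\CC^2$ is a submersion except over the singular points of members of the pencil. In particular, it is a submersion along $u=0$.

Let $(v,v')$ be a point of the cone over $X_0$ with $v\ne0$ and $v'\ne0$. By the choice of the pencils, $u$ is a submersion at $v$ or at $v'$. So the two systems in \eqref{family} are transversal there, and $\cX\to\Ao$ is smooth of relative dimension three.

Now let $v=0$, so that $v'$ lies over some $p'_j$. The hypersurface $\psi'=1$ is a local slice for the $\CC^*$-action. Since $u$ is a submersion at $v'$, on this slice the second system determines $x'$ as an analytic function of $(u,x,t)$. The first system becomes $f(u,x,t^r)=0$. So near this point $\cX$ is the affine cone over $V$, and $t$ is the coordinate $s$.

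A weighted blow-up replaces this cone by the total space of $\cO_V(-1)$. There $s$ vanishes simply along the zero section $V$ and along the total space of $\cO_V(-1)|_S=K_S$, and these meet transversally along $S$. The points with $v'=0$ are treated in the same way. By properness, the nearby fibers satisfy the conditions of Definition \ref{def-X}.
\end{proof}

\subsection{The flop to the Schoen three-fold}

Let $H$ be the pull-back of $\cO(1)$ to $Y$. It is trivial on $D$, and $H-\epsilon D$ is ample for small $\epsilon>0$. The coordinates $v$ and $v'$ in \eqref{Y} are sections of $H+K_S$ and $H+K_{S'}$. Therefore
\begin{equation}\label{H}
H=-K_S+\sum_jS_j=-K_{S'}+\sum_iS'_i.
\end{equation}

Let $R\to S$ be the blow-up of $p_1,\dots,p_d$, with exceptional curves $e_1,\dots,e_d$. Let $e_{d+1},\dots,e_9$ be the exceptional curves of $S\to\PP^2$. We define $R'$ likewise. Then $\Sigma=R\times_{\PP^1}R'$ is a Schoen three-fold. It contains $81$ disjoint $(-1,-1)$-curves $C_{ij}=e_i\times_{\PP^1}e'_j$, and these are exactly the curves contracted by $\Sigma\to\PP^2\times\PP^2$.

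\begin{lemm}\label{schoen}
The three-fold $Y$ is the flop of $\Sigma$ along the curves $C_{ij}$ with $i\le d$ and $j\le d'$. The number $H\cdot\beta$ is the left hand side of \eqref{deg}.
\end{lemm}

\begin{proof}
The two pencils define a map $K_S\oplus K_{S'}\to\cO^2$ on $S\times S'$. Its determinant vanishes on a three-fold $T$. The map has rank one on $T$, except at the points $(p_i,p'_j)$. At these points its four entries are local coordinates, so $T$ has nodes there. Now $Y$ parameterizes lines in the kernel, and $\Sigma$ parameterizes lines containing the image. These are the two opposite small resolutions of each node.

The strict transform of $S_j$ in $\Sigma$ is the pull-back of $e'_j$, and $-K_S=F+e_1+\dots+e_d$ on $R$. By \eqref{H},
\[
H=F+e_1+\dots+e_d+e'_1+\dots+e'_{d'}=-K_S-K_{S'}-F.\qedhere
\]
\end{proof}

\begin{lemm}\label{support}
If $(a,a')\ne(0,0)$ and $N_{g,\beta}(\Sigma)\ne0$, then $\beta$ satisfies \eqref{auto}.
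\end{lemm}

\begin{proof}
The divisors $h-e_i$, $h'-e'_j$ and $F$ are nef. This gives all the inequalities but the last. The construction \eqref{Y} and the proof of Lemma \ref{schoen} apply equally to $S=S'=\PP^2$. They show that the flop of all $81$ curves $C_{ij}$ is projective, and that $3h+3h'-F$ becomes the tautological line bundle on it. This line bundle is nef, because $\cO(3,0)\oplus\cO(0,3)$ is globally generated. Corollary \ref{flop}(2) gives $n\le3(a+a')$.
\end{proof}

\section{A modular formula for $X(d,d')$}

We compare two degenerations which share the component $Y$ and the double locus $D$. The first is that of Lemma \ref{degen}; its general fiber is $X=X(d,d')$ and its caps are copies of $V$ and $V'$. The second is the blow-up of $D\times0$ in $Y\times\Ao$; its general fiber is $Y$ and its caps are copies of $\PP_S$ and $\PP_{S'}$.

In both cases only graphs with all contact orders one contribute. By \eqref{vd}, a vertex in $Y$ then has virtual dimension zero. We denote the degree of its virtual class by $N_{g_v,\beta_v}(Y/D)$.

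For $\delta>0$, let $\cG_{g,\delta}$ be the set of such graphs of genus $g$ and $H$-degree $\delta$, in which the curve classes of the vertices in the caps have been forgotten. A cap vertex $v$ still has a genus $g_v$, a component of $D$, and a valence $k_v$. We have $k_v>0$, because the graph is connected and $H$ is trivial on the caps. For $\Gamma\in\cG_{g,\delta}$ with $s$ edges, we put
\[
\beta_\Gamma=\sum_{v\text{ in }Y}\beta_v,\qquad c(\Gamma)=\frac1{s!}\prod_{v\text{ in }Y}N_{g_v,\beta_v}(Y/D).
\]
Since $D\cdot\beta_\Gamma=s\ge0$, the degree of $\beta_\Gamma$ for the ample class $H-\epsilon D$ is at most $\delta$. So $\cG_{g,\delta}$ is finite.

Let $V_v$ and $\PP_v$ be the caps containing $v$ in the two degenerations. The degeneration formula reads
\begin{align}
N_{g,\delta}(X)&=\sum_{\Gamma\in\cG_{g,\delta}}c(\Gamma)\prod_vP_{g_v}(V_v;k_v),\label{degX}\\
N_{g,\beta}(Y)&=\sum_{\Gamma\in\cG_{g,\delta}}c(\Gamma)\sum_{(\gamma_v)}\prod_vP_{g_v,\gamma_v}(\PP_v),\qquad H\cdot\beta=\delta.\label{degY}
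\end{align}
The products are over the cap vertices. The inner sum in \eqref{degY} is over the classes $\gamma_v$ of $\PP_v$ which have degree $k_v$ on the boundary, and whose projections to $D\subset Y$ add up to $\beta-\beta_\Gamma$.

\begin{proof}[Proof of Theorem \ref{main}]
The classes $h$ and $h'$ are nef on $Y$. The class $h$ restricts to the class of a line on each $S_j$, and is trivial on each $S'_i$. The same holds for $h'$ with the roles exchanged. Let $M(a,a')$ be the sum of $N_{g,\beta}(Y)$ over the classes with
\[
H\cdot\beta=\delta,\qquad h\cdot\beta=a,\qquad h'\cdot\beta=a'.
\]
By Proposition \ref{local}(1), the corresponding sum of the right hand sides of \eqref{degY} has finitely many non-zero terms. Therefore
\begin{equation}\label{M}
M(a,a')=\sum_{\Gamma\in\cG_{g,\delta}}c(\Gamma)\sum_{(a_v)}\prod_vP_{g_v}(\PP_v;k_v,a_v).
\end{equation}
Here $a_v\ge0$; the $a_v$ attached to the $S_j$ add up to $a-h\cdot\beta_\Gamma$, and those attached to the $S'_i$ add up to $a'-h'\cdot\beta_\Gamma$.

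We claim that every non-zero term of \eqref{M} has $a,a'\le6\delta$. The cone of curves of $S$ is generated by $(-1)$-curves, and each of these has $h$-degree at most $6$. So $-6K_S-h$ is nef on $S$, and hence on $Y$. Using Proposition \ref{local}(2) and \eqref{H}, we get
\[
a\ \le\ h\cdot\beta_\Gamma+6\sum_jS_j\cdot\beta_\Gamma\ \le\ 6\Bigl(-K_S+\sum_jS_j\Bigr)\cdot\beta_\Gamma\ =\ 6\delta.
\]
The bound for $a'$ is symmetric.

Thus summing \eqref{M} over $0\le a,a'\le6\delta$ removes all constraints on the $a_v$. By Proposition \ref{local}(3) and \eqref{degX},
\begin{equation}\label{sum}
\sum_{0\le a,a'\le6\delta}M(a,a')=\sum_{\Gamma\in\cG_{g,\delta}}c(\Gamma)\prod_vP_{g_v}(V_v;k_v)=N_{g,\delta}(X).
\end{equation}

It remains to pass from $Y$ to $\Sigma$. If $(a,a')\ne(0,0)$, then $\beta$ is not a multiple of any $[C_{ij}]$. By Lemma \ref{schoen} and Corollary \ref{flop}(1), $N_{g,\beta}(Y)=N_{g,\beta}(\Sigma)$. By Lemma \ref{support}, these terms of \eqref{sum} add up to $\sum_{\beta\in\Lambda_\delta}N_{g,\beta}(\Sigma)$.

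The curves of $Y$ with $a=a'=0$ are $81$ disjoint $(-1,-1)$-curves. The $dd'$ flopped curves have $H$-degree one. So do the $(9-d)(9-d')$ curves $C_{ij}$ with $i>d$ and $j>d'$. The others have $H$-degree zero. Hence $M(0,0)$ counts the degree $\delta$ covers of $\nu$ disjoint $(-1,-1)$-curves. By the multiple cover formula of \cite{FP}, it is the coefficient of $\lambda^{2g-2}$ in $\nu\,\delta^{-1}(2\sin(\delta\lambda/2))^{-2}$. This proves \eqref{mainGW}.

Finally, the conditions \eqref{deg}--\eqref{auto} are homogeneous: for $r\ge1$, we have $\beta\in\Lambda_\delta$ if and only if $r\beta\in\Lambda_{r\delta}$. Consider the linear map which sends $Q^\beta$ to $Q^\delta$ if $\beta\in\Lambda_\delta$, and to zero if $\beta$ lies in no $\Lambda_\delta$. It commutes with $Q\mapsto Q^r$. Applying it to \eqref{GV} for $\Sigma$, and using the uniqueness of the expansion \eqref{GV} for $X$, we see that \eqref{mainGW} is equivalent to the formula for $\GV_{g,\delta}(X)$.
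\end{proof}

\begin{exam}
As a check on the geometry, we count lines for $d,d'\ge2$ using \eqref{degX}. There is a single vertex in $Y$. It is either the section given by a line on $S$ and a line on $S'$, which misses $D$, or one of the flopped curves, which meets one $S_j$ and one $S'_i$. So
\[
\GV_{0,1}(X)=l_d\,l_{d'}+dd'\,b_d\,b_{d'}.
\]
Here, for $d=2,3,4,5$, the number of lines on $S$ is $l_d=56,27,16,10$, and the number of lines through a general point of $V$ is $b_d=12,6,4,3$. For $X_{4,2}$, $X_{3,3}$, $X_{3,2,2}$ and $X_{2,2,2,2}$ we obtain $1280$, $1053$, $720$ and $512$, in agreement with \cite{LT}.
\end{exam}

\begin{proof}[Proof of Corollary \ref{cor}]
By \cite{Br}, $\mathrm{DT}'(X)$ is the generating series of stable pairs. By \cite{Pa}, after the substitution $-q=e^{i\lambda}$, this series is $\exp\bigl(\sum_{g,\,\delta>0}N_{g,\delta}(X)\lambda^{2g-2}Q^\delta\bigr)$. We insert \eqref{mainGW} and use
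\[
\exp\Bigl(\sum_{\delta\ge1}\frac{Q^\delta}{\delta\,(2\sin(\delta\lambda/2))^2}\Bigr)=\prod_{m\ge1}\bigl(1-(-q)^mQ\bigr)^m.\qedhere
\]
\end{proof}

\appendix
\section{The octic double solid}

The double cover $X_8$ of $\PP^3$ branched along a smooth octic also degenerates to a flop of $\Sigma$ with caps attached. Proposition \ref{local} does not apply to it, and we use a recursion instead.

We take $S=\PP^1\times\PP^1$ and $V=\PP^3$, embedded by quadrics, so that $d=8$ and $r=1$. We take $d'=2$, and define $Y$ and $D$ by \eqref{Y}.

\begin{theo}\label{octic}
The three-fold $Y$ is the flop of a Schoen three-fold along $16$ curves. The equations \eqref{degY} determine the numbers $N_{g,\beta}(Y/D)$ recursively from the coefficients of the $\Phi_{g,n}$ and the invariants of the caps $\PP_S$ and $\PP_{S'}$. The invariant $N_{g,\delta}(X_8)$ is the right hand side of \eqref{degX} in $H$-degree $2\delta$.
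\end{theo}

\begin{proof}
The proofs of Lemmas \ref{degen} and \ref{schoen} apply without change. Now $x'$ consists of one variable of weight one, which we take as $\psi'$, and one of weight two. For $t\ne0$, the first system in \eqref{family} says that the variables of weight one lie on the cone over the Veronese embedding of $\PP^3$. The second equation is quadratic in the variable of weight two. So the general fiber is $X_8$, and $H$ is twice the generator of its Picard group. This gives the first and the last assertions.

By Corollary \ref{flop}(1), $N_{g,\beta}(Y)=N_{g,\beta}(\Sigma)$ unless $\beta$ is a multiple of a flopped curve. In that case it is given by the multiple cover formula.

Let $\beta$ be a non-zero effective class which is non-negative on every component of $D$. We order the pairs $(\beta,g)$ by an ample degree of $\beta$, and then by $g$. In \eqref{degY}, every vertex in $Y$ precedes $(\beta,g)$, with one exception: the graphs with a single vertex in $Y$, of class $\beta$ and genus $g$. In these graphs each cap vertex has genus zero, valence one and the class of a fiber, so it contributes $1$. Hence $N_{g,\beta}(Y/D)$ occurs in \eqref{degY} with a positive coefficient, and we can solve for it.
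\end{proof}

\end{document}
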